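\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mR}{\mathbf{R}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
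\numberwithin{equation}{section}

\title[Anisotropic Maxwell equations at fixed frequency]{Uniqueness and nonuniqueness for the anisotropic Maxwell equations at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that electromagnetic measurements at one frequency, made on an arbitrary open part of the boundary, determine a smooth anisotropic medium with scalar impedance up to a change of coordinates. The manifold, the metric and the complex material parameters are all unknown, and there is no condition on the geometry. We also show that the statement is false without scalar impedance: there are smooth media, arbitrarily close to vacuum and not obtained from it by a change of coordinates, which have the same boundary measurements as vacuum. The uniqueness proof rests on an ultrahyperbolic energy estimate in negatively curved conformal metrics.
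\end{abstract}

\maketitle

\section{Introduction}

Fix a frequency $\omega>0$. By a \emph{medium} we mean a quadruple $(M,g,\eps,\mu)$, where $(M,g)$ is a smooth compact connected oriented Riemannian $3$-manifold with nonempty boundary, and $\eps,\mu\in C^\infty(M)$ are complex functions with positive real parts. Time-harmonic electric and magnetic fields in the medium are complex $1$-forms satisfying
\begin{equation} \label{maxwell}
*dE=i\omega\mu H,\qquad *dH=-i\omega\eps E.
\end{equation}
All the anisotropy is carried by $g$, so that waves of both polarizations travel at the same speed. Such media are said to have scalar impedance \cite{KLS}.

Write $t$ for the pullback of forms to $\p M$. The medium is \emph{nonresonant} if \eqref{maxwell} has no nonzero solution with $tE=0$. In this case $tE$ can be prescribed freely. Measurements on a nonempty open set $\Gamma\subseteq\p M$ are then encoded in the local admittance map
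\[
\Lambda^\Gamma: tE\mapsto tH|_\Gamma,\qquad tE\in C_c^\infty(\Gamma;T^*\Gamma\otimes\mC).
\]

Kenig, Salo and Uhlmann \cite{KSU} proved that $\Lambda^{\p M}$ determines $\eps$ and $\mu$ if $(M,g)$ is known and admissible, that is, conformally embedded in the product of a line and a simple surface. Our first result removes the admissibility condition, the knowledge of $(M,g)$, and the need to measure on the whole boundary.

\begin{thm} \label{thm:main}
Let $(M_j,g_j,\eps_j,\mu_j)$, $j=1,2$, be nonresonant media whose oriented boundaries share a nonempty open set $\Gamma$. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, then there are a diffeomorphism $F:M_1\to M_2$ with $F|_\Gamma=\mathrm{Id}$ and a smooth function $c>0$ such that
\[
F^*g_2=c^2g_1,\qquad \eps_1=c\,F^*\eps_2,\qquad \mu_1=c\,F^*\mu_2 .
\]
\end{thm}

Media related in this way always have the same map $\Lambda^\Gamma$, so nothing more can be determined. If the metric is known, no ambiguity is left.

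\begin{thm} \label{thm:fixed}
Let $(M,g,\eps_j,\mu_j)$, $j=1,2$, be nonresonant media. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$ for some nonempty open $\Gamma\subseteq\p M$, then $\eps_1=\eps_2$ and $\mu_1=\mu_2$.
\end{thm}

Next let $\Omega\subset\mR^3$ be a bounded connected open set with smooth boundary, and consider
\begin{equation} \label{maxwell_omega}
\nabla\times\vec E=i\omega\mu\vec H,\qquad \nabla\times\vec H=-i\omega\eps\vec E,
\end{equation}
where now $\eps$ and $\mu$ are smooth real symmetric positive definite matrices on $\overline\Omega$. Nonresonance and $\Lambda^\Gamma$ are defined as before. A diffeomorphism acts on the coefficients by $F_*\eps=(DF\,\eps\,DF^t/\det DF)\circ F^{-1}$.

\begin{thm} \label{thm:matrix}
Let $(\eps_j,\mu_j)$, $j=1,2$, be nonresonant, and let $\mu_j$ be a scalar function times $\eps_j$. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, then $\eps_2=F_*\eps_1$ and $\mu_2=F_*\mu_1$ for a diffeomorphism $F$ of $\overline\Omega$ with $F|_\Gamma=\mathrm{Id}$.
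\end{thm}

It is natural to expect the same conclusion for arbitrary pairs of matrices. This is false, even with full data and even near vacuum.

\begin{thm} \label{thm:counter}
Suppose that the vacuum $\eps=\mu=I$ is nonresonant in $\Omega$. There are nonresonant pairs $(\eps,\mu)$, equal to $(I,I)$ near $\p\Omega$ and arbitrarily close to it in $C^\infty(\overline\Omega)$, which have the same map $\Lambda^{\p\Omega}$ as vacuum although $\eps$ is not a scalar function times $\mu$. In particular $(\eps,\mu)\neq(F_*I,F_*I)$ for every $F$.
\end{thm}

The proof of Theorem \ref{thm:main} does not use complex geometrical optics solutions. Its plan is that of the recent preprints of OpenAI on the smooth anisotropic Calder\'on problem \cite{OA1} and on rank two connection Laplacians \cite{OA2}, and of Chen, Jiang, Liu and Tao on Schr\"odinger potentials \cite{CJLT}. There are five steps.
\begin{enumerate}
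\item[1.] Attach a common piece to the two media, on which their Green kernels agree.
\item[2.] Near an edge of the region of agreement, combine the two kernels into a kernel $K(x,y)$ solving the first system in $x$ and the second in $y$. Continue $K$ up to a thin tube around the diagonal.
\item[3.] Use $K$ to map local solutions of the first system to solutions of the second.
\item[4.] Estimate $K$ as the tube shrinks. Deduce that the map in Step 3 is very close to the identity, which in turn allows the tube to shrink further.
\item[5.] Glue the resulting local identifications.
\end{enumerate}
We also take from \cite{OA2} the use of frames made of solutions, and of an equation of conformal Killing type to control first moments. Steps 1 and 5 go back to the real analytic theory \cite{LU}, \cite{LTU}, \cite{LLS}. We prove everything that we need from these sources.

The theorems of \cite{OA1}, \cite{OA2}, \cite{CJLT} do not cover \eqref{maxwell}. Maxwell fields do satisfy an elliptic system of second order, but they form a proper subspace of its solutions, and only this subspace is measured. Our main contribution is a different Step 4, which replaces the spherical harmonic estimates of those papers. We take the tubes to be distance tubes of conformal metrics with negative curvature. Their boundaries are characteristic for $\Delta_x-\Delta_y$, and a Morawetz type identity for this operator has a favorable sign because the distance is convex. (Negative curvature plays a similar role for ray transforms in \cite{PS}.) The resulting estimate loses a fixed power of the radius of the tube. We recover the loss by using jets of Maxwell fields of high order.

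For isotropic media in $\mR^3$ and full data, uniqueness is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. Earlier partial data results restrict the geometry of the measurement sets \cite{COS}, \cite{COST}, \cite{As}, or require the coefficients to be known near the boundary \cite{BMR}; thus Theorem \ref{thm:fixed} appears to be new even for the Euclidean metric. Real analytic media are studied in \cite{Liu}, and boundary determination in \cite{JM}, \cite{HT}. For time domain data, media with scalar impedance were recovered in \cite{KLS}. Nonuniqueness at a fixed frequency is known for scalar equations \cite{DEHKN}, and transformations of the fields give invisible gyrotropic structures \cite{BSBG}. Theorem \ref{thm:counter} is obtained by applying different Liouville transformations to the two polarizations.

Section \ref{sec:notation} collects basic facts, and Section \ref{sec:reduction} passes from boundary data to interior data. Steps 2 and 3 occupy Sections \ref{sec:continuation} and \ref{sec:transfer}, and the main estimate is in Section \ref{sec:estimates}. Theorems \ref{thm:main}--\ref{thm:matrix} are proved in Section \ref{sec:recovery}, and Theorem \ref{thm:counter} in Section \ref{sec:counter}. Two auxiliary lemmas are proved in the appendices.

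\section{Notation and identities} \label{sec:notation}

On $1$-forms $*_{c^2g}=c\,*_g$, so $(g,\eps,\mu)$ and $(c^2g,\eps/c,\mu/c)$ give the same equations. In the proof of Theorem \ref{thm:main} we may therefore assume that
\begin{equation} \label{normalization}
\abs{\eps}=1 .
\end{equation}
We must then find an \emph{isomorphism}, meaning an orientation preserving isometry which preserves $\eps$ and $\mu$.

For a pair of $1$-forms $u=(E,H)$ and a pair of $2$-forms $\jmath=(\jmath_1,\jmath_2)$, put
\[
\cM u=(dH+i\omega\eps*E,\ dE-i\omega\mu*H),\qquad \br{u,\jmath}=\int E\wedge\jmath_1+H\wedge\jmath_2 .
\]
A \emph{solution} is a pair with $\cM u=0$. Stokes' theorem gives
\begin{equation} \label{green}
\br{u',\cM u}-\br{u,\cM u'}=\int_{\p M}E\wedge H'-E'\wedge H .
\end{equation}
Solutions satisfy $d(\eps*E)=d(\mu*H)=0$. Hence $du$ and $d*u$ are pointwise linear in $u$, and in any local frame $Lu=0$, where $L$ is $\Delta_gI_6$ plus a smooth system of first order.

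\begin{definition}
A real function $h$ is a \emph{Carleman weight} at a point if $dh\ne0$ there and $\nabla^2h$ has positive trace on every $2$-plane containing $\nabla h$.
\end{definition}

This condition is open and conformally invariant. By \cite[Theorem 8.3.1]{Ho} it implies, for large $\tau$ and $u$ supported near the point,
\begin{equation} \label{carleman}
\tau^3\norm{e^{\tau h}u}^2+\tau\norm{e^{\tau h}\nabla u}^2\le C\norm{e^{\tau h}Lu}^2 .
\end{equation}
Unlabeled norms are $L^2$ norms. We freely use interior estimates, and unique continuation from open sets, for systems whose principal part is a Laplacian.

We also use the standard variational theory (see \cite{Le}, \cite[Appendix A]{KSU}). The form $\int\mu^{-1}dE\wedge*dE'-\omega^2\eps E\wedge*E'$ on $\{E\in L^2;\ dE\in L^2,\ tE=0\}$ is Fredholm of index zero. For a nonresonant medium it is invertible, and solutions depend continuously on the data in $C^\infty(M)$. Let $G\jmath$ be the solution of $\cM u=\jmath$, $tE=0$. The kernel $G(x,y)$, defined by $G\jmath(x)=\br{G(x,\cdot),\jmath}$, is symmetric by \eqref{green}. Off the diagonal it is a solution in each variable, so it is annihilated by $L_x+L_y$. Locally it is a distribution of finite order, and rescaled interior estimates give, on compact subsets of the interior,
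\begin{equation} \label{green_bound}
\abs{\p^\alpha G(x,y)}\le C\abs{x-y}^{-N_0},\qquad\abs\alpha\le2,
\end{equation}
for some $N_0$.

Let $J^l_x$ be the space of $l$-jets of local solutions at an interior point $x$. Let $\cG_l$ consist of the pairs $(d\phi,d\psi)$, where $\phi,\psi$ are homogeneous harmonic polynomials of degree $l+1$ on $(T_xM,g)$. The next lemma is proved in Appendix \ref{app:jets}.

\begin{lemma} \label{lemma:jets}
Let $O_0$ be a nonempty open set in the interior of a nonresonant medium.
\begin{enumerate}
\item[(a)] $J^l$ is a smooth vector bundle, $J^0=\cG_0$ has rank $6$, and the kernel of $J^l\to J^{l-1}$ is $\cG_l$.
\item[(b)] If $x\notin\overline{O_0}$, the jets of $G\jmath$, $\jmath\in C_c^\infty(O_0)$, fill $J^l_x$.
\item[(c)] The values of $G\jmath$, $\jmath\in C_c^\infty(O_0)$, at two distinct interior points can be prescribed arbitrarily.
\end{enumerate}
\end{lemma}

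In a local frame, an \emph{operator of order $l$ on solutions} is a section of $\Hom(J^l,\mC^6)$, and its \emph{symbol} is its restriction to $\cG_l$. A symbol is \emph{scalar} if it is that of $q(\p)I_6$ for a homogeneous polynomial $q$ of degree $l$.

\begin{lemma} \label{lemma:symbols}
A scalar symbol determines $q(\zeta)$ modulo $g^{-1}(\zeta,\zeta)$. If $\xi\in\mC^3\setminus0$, the map $\Sigma\mapsto\Sigma\circ\p_\xi$ from $\Hom(\cG_l,\mC^6)$ to $\Hom(\cG_{l+1},\mC^6)$ is injective. If $l=1$ and $\Sigma\circ\p_\xi$ is scalar, then $\Sigma$ is scalar.
\end{lemma}
\begin{proof}
Harmonic polynomials of degree $l$ are dual to the degree $l$ part $\cR_l$ of $\mC[\zeta]/(g^{-1}(\zeta,\zeta))$. Parametrizing the null conic identifies $\cR_l$ with binary forms of degree $2l$, so there are no zero divisors. A symbol is a $6\times2$ matrix over $\cR_{l+1}$, and composition with $\p_\xi$ is multiplication by $\xi\cdot\zeta$. The scalar symbols are $q\iota$, where $\iota$ is a fixed matrix whose entries span $\cR_1$. This gives the first two claims. If $(\xi\cdot\zeta)\Sigma=q\iota$, then $\xi\cdot\zeta$ divides $q$, because the entries of $\iota$ have no common zero on the conic.
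\end{proof}

\section{Reduction to interior measurements} \label{sec:reduction}

Assume the hypotheses of Theorem \ref{thm:main} and \eqref{normalization}. Near $\Gamma$ we identify the two manifolds by their boundary normal coordinates, so that $g_j=h_j+dx_3^2$ with $x_3\geq0$.

\begin{lemma} \label{lemma:boundary}
The Taylor series of $(h_j,\eps_j,\mu_j)$, $j=1,2$, agree on $\Gamma$.
\end{lemma}
\begin{proof}
Work first with one medium. Fix a chart in $\Gamma$ and $\xi\in\mR^2\setminus0$, and let $\abs\xi$ be the length of $\xi$ in $h(x',0)$. Consider formal series of forms
\[
e^{i\tau x'\cdot\xi-z\abs\xi}\sum_{k\ge k_0}\tau^{-k}p_k(x',z),\qquad z=\tau x_3,
\]
where the $p_k$ are polynomials in $z$ with a fixed compact support in $x'$. Smooth coefficients act through their Taylor series in $x_3=z/\tau$.

The leading part of $d$ is $\tau(i\xi\wedge{}+dx^3\wedge\p_z)$. It is exact, a homotopy being given by contraction with a tangential vector. So every closed series has a primitive which is smaller by a factor $\tau^{-1}$. On functions, the leading part of $d\eps*d$ is a nonzero multiple of $\tau^2(\p_z^2-\abs\xi^2)$, which is surjective on polynomials times $e^{-z\abs\xi}$. Correcting primitives by gradients, we obtain a linear map $S_\eps$ on closed $2$-forms which gains $\tau^{-1}$ and satisfies $dS_\eps\beta=\beta$, $d(\eps*S_\eps\beta)=0$. Define $S_\mu$ likewise. For any test function $a(x')$ there is also a series $\phi$ with $d(\eps*d\phi)=0$ and leading amplitude $\tau^{-1}a$. Iterating
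\[
E=d\phi+i\omega S_\eps(\mu*H),\qquad H=-i\omega S_\mu(\eps*E)
\]
gives a formal solution in which $E$ has leading amplitude $a(i\xi,-\abs\xi)$ and $H$ has amplitude $O(\tau^{-1})$. Truncate the series at high order and cut off in $x_3$. By wellposedness, the result differs from a true solution with the same $tE$ by an arbitrarily high power of $\tau^{-1}$.

Take such approximate solutions $(E_1,H_1)$ and $(E_2,H_2)$ for the two media, with covectors $\xi$ and $-\xi$. By \eqref{green} and $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, the integral $\int_\Gamma E_1\wedge H_2-E_2\wedge H_1$ vanishes for the true solutions. Stokes' theorem in the collar then shows that
\[
\int E_2\wedge(\eps_1*_1-\eps_2*_2)E_1-H_2\wedge(\mu_1*_1-\mu_2*_2)H_1=O(\tau^{-N}),
\]
with $N$ as large as we wish. Suppose the normal derivatives of order less than $k$ agree, and put $c_j=\eps_j(\det h_j)^{1/2}$. Since the amplitudes are arbitrary, the coefficient of $\tau^{-k-1}$ gives
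\[
\p_3^k(c_1h_1^{-1}-c_2h_2^{-1})(\xi,\xi)+\p_3^k(c_1-c_2)\abs\xi_1\abs\xi_2=0\quad\text{on }\Gamma .
\]
For $k=0$ this says $c_1\abs\xi_1=c_2\abs\xi_2$. For $k\ge1$ we multiply it by $c_1=c_2$. In both cases the matrices $c_j^2h_j^{-1}=\eps_j^2\operatorname{adj}(h_j)$ agree to order $k$. By \eqref{normalization} and $\re\eps>0$, the pair $(\eps,h)$ is a smooth function of this matrix. Exchanging the roles of $E$ and $H$ gives the same conclusion for $\mu$.
\end{proof}

\begin{prop} \label{prop:cap}
Let $\Gamma_0\Subset\Gamma$ be open and nonempty. One can attach the same open set $O$ to both media, along a neighborhood of $\Gamma_0$, so that the extended media $\tilde M_j$ are nonresonant and their Green kernels satisfy $G_1=G_2$ on $O\times O$.
\end{prop}
\begin{proof}
Extend the first medium smoothly to $x_3<0$, keeping \eqref{normalization}. By Lemma \ref{lemma:boundary} the same extension serves for the second medium over $\Gamma$. Let $0\le\phi\in C_c^\infty(\Gamma)$ be positive on $\overline{\Gamma_0}$, move the boundary to $x_3=-\phi(x')$, and put $O=\{-\phi<x_3<0\}$. If $\phi$ is small, $\tilde M_j$ is diffeomorphic to $M_j$ with slightly perturbed coefficients, so its variational form is still invertible.

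Let $\jmath\in C_c^\infty(O)$. The electric trace of $G_1\jmath$ on $\p M_1$ is smooth and compactly supported in $\Gamma$. Replace $G_1\jmath|_{M_1}$ by the solution in $M_2$ with this trace. The tangential traces of both fields match across the interface. The new field therefore solves the problem defining $G_2\jmath$, and $G_1\jmath=G_2\jmath$ in $O$.
\end{proof}

The core of the paper is a local statement. Let $Q\subset\mR^3$ be a small open cube centered at $0$, which is an interior chart for two nonresonant media, and let $W=Q\cap\{x_3<0\}$. Choose a frame for each medium, so that fields are $\mC^6$-valued functions. We assume:
\begin{enumerate}
\item[(A1)] The media and the frames agree on $W$, $G_1=G_2$ on $W\times W$, and $g_1(0)=I$.
\item[(A2)] Constant functions solve both systems. For $i=1,2,3$ there are solutions $w^i_j$ of $\cM_jw^i_j=0$ with $w_1^i=w_2^i$ in $W$, such that the first components of $w_1^i$ and $w_2^i$ have the same real part in $Q$. These three real parts have independent differentials.
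\end{enumerate}

\begin{thm} \label{thm:local}
Assume (A1) and (A2). There is a neighborhood of $0$ in which $u_1=u_2$ whenever $\cM_ju_j=0$ in $Q$ and $u_1=u_2$ in $W$.
\end{thm}

Sections \ref{sec:continuation}--\ref{sec:estimates} take place in this setting. In them, and in the proof of Theorem \ref{thm:local}, we multiply $L_2$ by a positive function, equal to $1$ on $W$, so that its principal coefficients satisfy $g_{1,ik}g_2^{ik}=3$. The symbol $g_2$ refers to this rescaled metric.

\section{Continuation of the Green kernel} \label{sec:continuation}

A \emph{bisolution} is a smooth $\mC^6\otimes\mC^6$-valued function annihilated by $\cM_1$ in $x$ and the first index, and by $\cM_2$ in $y$ and the second index. Bisolutions obey unique continuation, since they are annihilated by $L_{1,x}+L_{2,y}$. The following lemma is a version of the product continuation in \cite{OA1}, \cite{CJLT}; see Appendix \ref{app:cross}.

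\begin{lemma} \label{lemma:cross}
Let $h_1,h_2$ be Carleman weights for $g_1,g_2$ at $x_0,y_0$, vanishing at these points. A bisolution defined in $\{h_1(x)+h_2(y)>0\}$ near $(x_0,y_0)$ extends as a bisolution to a neighborhood of $(x_0,y_0)$.
\end{lemma}

For $x\neq y$, put $K=G_1$ if $y\in W$ and $K=G_2$ if $x\in W$. By (A1) this defines a bisolution on an open set $\cW_0$. Call an open subset of $Q\times Q$ a \emph{lower set} if it avoids the diagonal and is preserved, within $Q\times Q$, by translation in the direction $-(e_3,e_3)$. Every component of a lower set meets $\cW_0$. Hence any two extensions of $K$ to lower sets containing $\cW_0$ agree where both are defined. So there is a largest lower set $\cW$ to which $K$ extends. Put
\[
Z=(Q\times Q)\setminus\cW .
\]
At points of $Z$ off the diagonal we have $x_3,y_3\ge0$.

\begin{lemma} \label{lemma:max}
Let $p\in Z$ be off the diagonal, and let $r$ be smooth near $p$ with $(\p_{x_3}+\p_{y_3})r(p)<0$. Then $r|_Z$ has no local maximum at $p$ in either of the following cases.
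\begin{enumerate}
\item[(a)] $r=h_1(x)+h_2(y)$ with Carleman weights $h_j$.
\item[(b)] At $p$ we have $d_xr\ne0$, $d_yr\ne0$ and, for some $c>0$ and some product of metrics conformal to $g_1$ and $g_2$,
\[
\nabla^2r(v,v)\ge c\big(\abs{v_x^\perp}^2+\abs{v_y^\perp}^2-\tfrac14\abs v^2\big).
\]
Here $\perp$ denotes the part orthogonal to $\nabla_xr$, respectively $\nabla_yr$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At a local maximum, $\cW$ contains $\{r>r(p)\}$ near $p$. Lemma \ref{lemma:cross} extends $K$ from this set to a small cylinder $\mathcal C$ around $p$ with axis parallel to $(e_3,e_3)$. Take $\mathcal C$ so thin that its lowest quarter lies in $\{r>r(p)\}$. Then $\mathcal C\cap\cW$ is connected and $\mathcal C\cup\cW$ is a lower set. This contradicts the maximality of $\cW$.

(b) In normal coordinates let $h_1=d_xr(p)\cdot x+\frac c2(\abs{x^\perp}^2-\frac13\abs x^2)$, and define $h_2$ likewise. These are Carleman weights, and $r-r(p)\ge h_1+h_2$ near $p$. Now apply (a).
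\end{proof}

If $r$ is the distance function in a convex set where the sectional curvatures are at most $-k<0$, the second variation formula gives
\begin{equation} \label{convexity}
\nabla^2r(v,v)\ge c\big(r^{-1}\abs{v_x^\perp-Pv_y^\perp}^2+kr(\abs{v_x^\perp}^2+\abs{v_y^\perp}^2)\big).
\end{equation}
Here $P$ is parallel transport from $y$ to $x$, and $c>0$ depends only on an upper bound for $kr^2$. Indeed, the left side is at least $\int_0^r\abs{J'}^2+k\abs J^2$, where $J$ is the Jacobi field with end values $v_y^\perp,v_x^\perp$.

\begin{lemma} \label{lemma:thin}
As $(x,y)\to(0,0)$ in $Z$ with $x\neq y$, one has $\abs{x-y}=o(y_3)$.
\end{lemma}
\begin{proof}
Let $q\in[0,\infty]$ be the upper limit of $\abs{x-y}^2/(x_3y_3)$. Since $x_3\le y_3+\abs{x-y}$, it suffices to exclude $q>0$. Suppose $q>0$ is attained along $(x_k,y_k)$. Dilate by $\abs{x_k-y_k}^{-1}$ around $(y_k',0)$. Along a subsequence, the dilated points converge to some $(x_0,y_0)$ with $\abs{x_0-y_0}=1$, and the dilates of $Z$ converge locally to a closed set $Z_\infty$.

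Lemma \ref{lemma:max}(a) holds for $Z_\infty$ and the Euclidean metric. In fact, subtracting a small quadratic function makes a local maximum strict, and it then produces local maxima on the approximating sets. Part (b) follows as before.

If $q<\infty$, the function $\abs{x-y}^2/(x_3y_3)$ has a local maximum on $Z_\infty$ at $(x_0,y_0)$. So does the hyperbolic distance of the upper half space, which is an increasing function of it. This contradicts (b) and \eqref{convexity}.

If $q=\infty$, one of the two points, say $y_0$, has third coordinate zero. The set $S=\{x\ne y_0;\ (x,y_0)\in Z_\infty\}$ is a nonempty proper closed subset of $\mR^3\setminus\{y_0\}$. Choose a closed ball avoiding $y_0$, with center $z$, which meets $S$ only at one boundary point $x_*$. The functions $h_1=\abs{x-z}^{-1}$ and $h_2=\abs{y-y_0+e_3}^{-1}$ are Carleman weights. They have strict maxima on $S$ at $x_*$, and on $\{y_3\ge0\}$ at $y_0$, respectively. As $s\to0^+$, the maximum points of $sh_1+h_2$ on a fixed small compact neighborhood of $(x_*,y_0)$ in $Z_\infty$ therefore tend to $(x_*,y_0)$. Since $\p_3h_2<0$ there, this contradicts (a).
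\end{proof}

\section{The transfer operator} \label{sec:transfer}

Let $f(y)=y_3+\abs{y'}^2-C_0y_3^2$, with $C_0$ so large that $-f$ is a Carleman weight for $g_1$ at $0$. For small $\kappa\geq0$ put
\[
\Omega_\kappa=\{y\text{ near }0;\ y_3\ge0,\ f(y)\le\kappa\}.
\]
There $f\ge y_3/2+\abs{y'}^2$, so these sets are compact and shrink to $0$ with $\kappa$. Let $0<\delta<1$. By Lemma \ref{lemma:thin}, for all small $b>0$,
\begin{equation} \label{initial}
Z_y:=\{x;\ \abs x\le3b,\ (x,y)\in Z\}\subset\overline B\big(y,\tfrac{\delta}{20}\max(y_3,0)\big),\qquad\abs y\le b .
\end{equation}
For $y\in\Omega_\kappa$ this radius is at most $\delta f(y)/10$. The numbers $\delta$ and $b$ will be fixed in Section \ref{sec:estimates}. In this section constants may depend on them.

Let $\cM_1u=0$ in $B(0,b/2)$. For $\abs y<b/10$ define
\[
Tu(y)=-\br{u,[\cM_1,\chi]K(\cdot,y)},
\]
where $\chi\in C_c^\infty(B(0,b/4))$ equals $1$ near $Z_y$. By \eqref{green} this does not depend on $\chi$. Using one $\chi$ for all $y$, we see that $\cM_2Tu=0$ and that $T$ is continuous from $L^2$ to $C^\infty$. With $G_1$ in place of $K$ the formula gives $u(y)$. Thus
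\begin{equation} \label{TminusI}
(Tu-u)(y)=-\br{u,[\cM_1,\chi]R(\cdot,y)},\qquad R=K-G_1 .
\end{equation}
In particular $Tu=u$ in $W$. By unique continuation, $Tu_1=u_2$ for any pair as in Theorem \ref{thm:local}. Our aim is to show that
\[
e(\kappa)=\sup\{\norm{Tu-u}_{C^3(\Omega_\kappa)};\ \cM_1u=0,\ \norm u_{L^2(B(0,b/2))}\le1\}
\]
vanishes for some $\kappa>0$.

From now on $J^l$ and $\cG_l$ refer to $\cM_1$. Near $0$ each $J^l$ is spanned by finitely many solutions in $Q$. Let $\ell_2$ be the restriction of $L_2$ to $J^2$, and put $\fm=\abs{g_2-g_1}+\abs{\p(g_2-g_1)}$. For solutions $u$ we have $L_2u=L_2(u-Tu)$. By Lemma \ref{lemma:symbols}, the symbol of $\ell_2$ determines the trace free tensor $g_2^{-1}-g_1^{-1}$. Hence
\begin{equation} \label{e1}
\abs{\ell_2(y)}+\fm(y)\le Ce(\kappa),\qquad y\in\Omega_\kappa .
\end{equation}
Unique continuation in $y$ also gives $K(x,\cdot)=T(G_1(x,\cdot))$ for $3b/4\le\abs x\le3b$. For these $x$,
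\begin{equation} \label{e2}
\abs{\p^\alpha R(x,y)}\le Ce(\kappa),\qquad y\in\Omega_\kappa,\ \abs\alpha\le2 .
\end{equation}

To bound $e$ in terms of $R$ we need two tools, valid uniformly for small $\kappa$. Each point of $\Omega_\kappa$ is the vertex of a cone of fixed size in $\Omega_\kappa\cup W$. So if $\phi$ ranges over a bounded subset of $C^\infty$ and vanishes in $W$, interpolation gives
\begin{equation} \label{interpolation}
\norm\phi_{C^n(\Omega_\kappa)}\le C_n\norm\phi_{L^1(\Omega_\kappa)}^{3/4}\quad\text{for every }n .
\end{equation}
The second tool is classical, see \cite{Sm}.

\begin{lemma} \label{lemma:finite}
Let $\cD$ be a first order system whose principal symbol at $0$ is injective for all $\xi\in\mC^3\setminus0$. There is $k$ such that $\norm\phi_{C^n(\Omega_\kappa)}\le C_n\norm{\cD\phi}_{C^{n+k}(\Omega_\kappa)}$ for smooth $\phi$ vanishing in $W$.
\end{lemma}
\begin{proof}
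Apply the Nullstellensatz to the maximal minors of the symbol. For some $k$, each $\xi^\alpha I$ with $\abs\alpha=k$ is then a polynomial left multiple of the symbol. Thus the derivatives of $\phi$ of order $k$ are linear combinations of its lower derivatives and of derivatives of $\cD\phi$ of order $k-1$. This is a maximal rank condition, so it holds near $0$ with smooth coefficients. Integrate the resulting ODE for the $(k-1)$-jet of $\phi$ along vertical segments starting in $W$, and then differentiate.
\end{proof}

\begin{prop} \label{prop:transfer}
For every integer $m\ge2$ there are $\kappa_0,C>0$ with the following property. Let $\kappa\le\kappa_0$, and let $s:\Omega_\kappa\to(0,b/20]$ be continuous with $Z_y\subset B(y,s(y))$. Then
\[
e(\kappa)\le C(\max s)^{m/2}\norm R_{L^2(\Sigma_\kappa)}^{1/2},
\]
where $\Sigma_\kappa=\{(x,y);\ y\in\Omega_\kappa,\ \frac32s(y)<\abs{x-y}<2s(y)\}$.
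\end{prop}
\begin{proof}
Put $\alpha=(\max s)^m\norm R_{L^2(\Sigma_\kappa)}$. As $e$ is bounded, we may assume $\alpha\le1$.

\emph{Approximation by a differential operator.} Choose linear maps $\pi_y$, smooth in $y$, which assign to each element of $J^m_y$ a solution with that jet, taken from a fixed finite dimensional space. Define an operator of order $m$ on solutions by
\[
Au(y)=\big((T-I)\pi_yj^m_yu\big)(y).
\]
Its coefficients are smooth, vanish in $W$, and do not depend on $s$ or $\kappa$. Apply \eqref{TminusI} to $u-\pi_yj^m_yu=O(\abs{x-y}^{m+1})$, with $d\chi=O(1/s)$ supported in $\frac32s<\abs{x-y}<2s$. For $\norm u\le1$ we get
\begin{equation} \label{residual}
\norm{Tu-u-Au}_{L^1(\Omega_\kappa)}\le C\alpha .
\end{equation}
Let $\beta=\norm A_{C^0(\Omega_\kappa)}$. Call a quantity \emph{negligible} if it is $O(\alpha^{3/4}+\beta^{3/2})$ in every $C^n(\Omega_\kappa)$. By \eqref{interpolation}, $Tu-u-Au$ is negligible, and $A$ and $\ell_2$ are $O(\alpha^{3/4}+\beta^{3/4})$ in every $C^n(\Omega_\kappa)$. We claim that $A$ is negligible.

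The operator $\ell_2-(g_2^{ik}-g_1^{ik})\p_i\p_k$ vanishes on $\cG_2$, so it has order one on solutions. Extend it to all $1$-jets by a fixed projection onto $J^1$, and add back the second order term. This gives a differential operator $D$ which equals $L_2$ on solutions, has real scalar principal part, and has coefficients linear in $\ell_2$. The operator $L'=L_2-D$ annihilates solutions and has principal part $\Delta_{g_1}$. Since $DA$ is negligible and $L_2Tu=0$,
\begin{equation} \label{linearized}
L'A+D\ \text{ is negligible as an operator on solutions.}
\end{equation}

\emph{Terms of order at least two.} Fix smooth splittings of the maps $J^l\to J^{l-1}$, and write $A=\sum_{l\le m}A_l$, where $A_l\in\Hom(\cG_l,\mC^6)$ is regarded as an operator of order $l$. Extend $A_l$ to all jets by a fixed projection. On solutions $L'A_l=[L',A_l]$ has order $l+1$. Its symbol is $\cD_lA_l$, where $\cD_l$ is a first order system with principal symbol $\Sigma\mapsto2\Sigma\circ\p_{\xi^\sharp}$. By Lemma \ref{lemma:symbols}, Lemma \ref{lemma:finite} applies to $\cD_l$. If $l\ge2$ and $A_{l+1},\dots,A_m$ are negligible, then \eqref{linearized} shows that $\cD_lA_l$ is negligible, and so is $A_l$. Hence $A_m,\dots,A_2$ are negligible.

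\emph{Terms of order one and zero.} Now $\cD_1A_1$ plus the symbol of $D$ is negligible. The operator $\cD_1$ maps scalar symbols to scalar symbols, since $[L',v\cdot\p]$ has the principal part of $[\Delta_{g_1},v\cdot\p]$. It therefore induces an operator between the quotients by scalar symbols. By the last claim of Lemma \ref{lemma:symbols}, Lemma \ref{lemma:finite} applies to this operator too. As $D$ has scalar symbol, we find that $A=v\cdot\p+A'$ up to negligible terms, with a complex vector field $v$ and a matrix $A'$ which vanish in $W$.

On scalar symbols $\cD_1$ is a real operator, and the symbol of $D$ is real. So $\cD_1\im v$ is negligible, and hence so is $\im v$. By (A2), $T$ fixes constants, so $A'$ is negligible. Also the first component of $Tw_1^i-w_1^i$ has zero real part. Thus $\re v$ applied to three functions with independent differentials is negligible, and so is $\re v$. This proves the claim.

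We have shown that $\beta\le C(\alpha^{3/4}+\beta^{3/2})$. Since $A$ vanishes at $0$, $\beta$ is small if $\kappa_0$ is, and then $\beta\le C\alpha^{3/4}$. By \eqref{interpolation} and \eqref{residual}, $e(\kappa)\le C\alpha^{9/16}\le C\alpha^{1/2}$.
\end{proof}

\section{Norm estimates} \label{sec:estimates}

We use small parameters $\delta,b,a,\eta$, chosen in this order, and a variable $\sigma$ with $0<\sigma\le\eta\le a^2$. Constants $c,C$ are independent of $b,a,\eta,\sigma$, and also of $\delta$ until $\delta$ is fixed. Constants $C'$ may depend on everything except $\eta$ and $\sigma$.

Define $\vr>0$ by
\begin{equation} \label{rho}
\vr+\sigma\log\vr=f-\eta .
\end{equation}
It is an increasing function of $f$, whose value at $f=\kappa$ we denote by $\vr_\kappa$. Where $f\le2a$,
\begin{equation} \label{rho_bounds}
f-\eta+\sigma\le\vr\le3a .
\end{equation}
If $\kappa<\eta$, then $\vr_\kappa\to0$ as $\sigma\to0$. Put
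\[
\gamma_j=\vr^{-2}g_j,\quad\psi=-\log\vr,\quad\lambda=(\vr+\sigma)^{-1},\quad\ell=\lambda\vr,\quad k=\vr\ell+\ell^3 .
\]
Then $d\psi=-\lambda\,df$ and $d\lambda=-\vr\lambda^3df$. Where $f\le2a$ we have $\lambda\ge1/(4a)$, $\abs{\p^\alpha\psi}\le C_\alpha\lambda^{\abs\alpha}$ for $\alpha\ne0$, and
\begin{equation} \label{sizes}
\vr\le\ell\le1,\qquad\lambda\vr^2\le k,\qquad\ell^4\le k\le2\ell^2 .
\end{equation}

Let $y\in\Omega_a$. On $B(y,\vr(y)/10)$ we have $f\le2a$, and $\vr,\lambda,\ell,k$ are comparable to their values at $y$. In the coordinates $(x-y)/\vr(y)$, all derivatives of $\gamma_1$ of positive order are $O(\ell)$, and its curvature is $O(\ell^2)$. Let $r(x,y)$ and $P$ be the distance and parallel transport of $\gamma_1$. For small $\delta,a$ it follows that $r$ is smooth where $0<r\le6\delta$, and that there
\begin{equation} \label{geometry}
0.99\le\frac{r\vr(y)}{\abs{x-y}}\le1.01,\quad P=I+O(\ell),\quad\abs{\Delta_{\gamma_1,x}r-\Delta_{\gamma_1,y}r}\le Cr\ell^2 .
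\end{equation}
The last bound holds because both terms are $2/r+O(r\ell^2)$.

\begin{lemma} \label{lemma:curvature}
If $a$ is small, then on these balls the sectional curvatures of $\gamma_1$ are at most $-ck$, and $\Delta_{\gamma_1}\psi\ge c\ell^2$. Moreover $(\p_{x_3}+\p_{y_3})r<0$ where $0<r\le6\delta$.
\end{lemma}
\begin{proof}
Let $\Pi$ be a $2$-plane, and split $\nabla f=\nabla f^\Pi+\nabla f^\perp$, all with respect to $g_1$. The formula for a conformal change reads
\[
-\vr^{-2}\sec_{\gamma_1}(\Pi)=\vr\lambda^3\abs{\nabla f^\Pi}^2+\lambda^2\abs{\nabla f^\perp}^2-\lambda\tr_\Pi\nabla^2f-\sec_{g_1}(\Pi).
\]
Since $-f$ is a Carleman weight, $C\abs{\nabla f^\perp}^2-\tr_\Pi\nabla^2f\ge c$ for all planes near $0$. As $\lambda$ is large and $\vr\lambda\le1$, the right side is at least $c(\vr\lambda^3+\lambda)=c\vr^{-2}k$. Next, $\Delta_{\gamma_1}\psi=\vr^2(\Delta_{g_1}\psi+\abs{d\psi}_{g_1}^2)\ge\vr^2(c\lambda^2-C\lambda)$. Finally $\p_3\gamma_1$ is negative definite, since $\p_3\psi\le-c\lambda$. The last claim follows from the first variation of length.
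\end{proof}

We now assume, for a given $\sigma$, that
\begin{equation} \label{hyp}
\fm(y)\le\vr(y)^3\quad\text{and}\quad Z_y\subset B(y,s(y))\quad\text{for }y\in\Omega_a,\qquad\text{where }s=\delta\vr .
\end{equation}
The second condition improves itself.

\begin{lemma} \label{lemma:tube}
If $a$ is small and \eqref{hyp} holds, then $Z_y\subset\overline B(y,s(y)/2)$ for $y\in\Omega_a$.
\end{lemma}
\begin{proof}
Let $r$ attain its maximum over $\{(x,y);\ y\in\Omega_a,\ x\in Z_y\}$ at $p=(x,y)$. By \eqref{geometry} it suffices to show $r(p)\le\delta/3$. Suppose not. Where $f\ge2\eta$ we have $\vr\ge f/2$, so \eqref{initial} forces $f(y)<2\eta<a$. Hence $p$ is a local maximum of $r|_Z$. Lemma \ref{lemma:curvature} gives \eqref{convexity} for $\gamma_1\oplus\gamma_1$. Passing to $\gamma_1\oplus\gamma_2$ causes errors $O(\vr^3)\abs v^2$, which are small compared with $\delta k\abs v^2$. This contradicts Lemma \ref{lemma:max}(b).
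\end{proof}

Here is the main estimate. The set $\Sigma_{a/2}$ is as in Proposition \ref{prop:transfer}.

\begin{prop} \label{prop:estimate}
One can fix $\delta$, $b$ and an exponent $N$ so that, for all small $a$, condition \eqref{hyp} implies
\[
\norm R_{L^2(\Sigma_{a/2})}\le C'\Theta,\qquad\Theta=1+\sup_{0\le\kappa\le a}\vr_\kappa^{-N}e(\kappa).
\]
\end{prop}
\begin{proof}
Let $\vartheta(y)$ be a cutoff equal to $1$ for $f\le a/2$ and to $0$ for $f\ge3a/4$. On $\{\delta\le r\le5\delta\}$ consider
\[
U(x,y)=\vr(x)^{1/2}\vr(y)^{1/2}\vartheta(y)R(x,y).
\]
By \eqref{hyp} it is smooth. Since $R=0$ for $y\in W$, it is supported in $y\in\Omega_a$. Gradients $\nabla$, their lengths, and the integrals of $\fn$ below are taken with respect to $\gamma_1\oplus\gamma_1$, the entries of $U$ being treated as scalars. Put
\[
\nabla^hU=\nabla_xU+P\nabla_yU,\qquad\fn=\abs{\nabla^hU}^2+\delta^2k\abs{\nabla_xU}^2+\ell^2\abs U^2 ,
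\]
and note that $\delta^2k\abs{\nabla U}^2\le C\fn$. We call $\{\delta<r<4\delta\}$ the inner region and $\{4\delta<r<5\delta\}$ the outer region.

The powers of $\vr$ in $U$ cancel the first order terms created by the conformal change:
\[
\Delta_{\gamma_j}(\vr^{1/2}u)=\vr^{5/2}(\Delta_{g_j}u+O(\lambda^2)u).
\]
Since $L_{1,x}R=0$, it follows that
\begin{equation} \label{equations}
\abs{\Delta_{\gamma_1,x}U}+\abs{\Delta_{\gamma_2,y}U}\le C(\vr\abs{\nabla U}+\ell^2\abs U+\abs S),\qquad S=\vr^3L_{2,y}(\vartheta R).
\end{equation}
We have $L_{2,y}R=-L_{2,y}G_1$, which is $O(\vr^{-N_0}e(f))$ by \eqref{green_bound} and \eqref{e1}. Where $d\vartheta\ne0$ we have $\vr\ge a/4$, and by \eqref{initial} the points $(x,y)$ stay in a compact subset of $\cW$ independent of $\eta,\sigma$. Hence $\int\abs S^2\le C'\Theta^2$ if $N\ge N_0$.

\medskip
\emph{Step 1: the inner region is controlled by the outer one.} We claim that
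\begin{equation} \label{inward}
\int_{\rm in}\fn\le C\int_{\rm out}\fn+C'\Theta^2 .
\end{equation}
Consider the metric of signature $(3,3)$
\[
\mathsf h=\gamma_1\oplus(-\theta\gamma_2),\qquad\theta=\abs{d_yr}_{\gamma_2}^2 ,
\]
with gradient $\tilde\nabla$ and Laplacian $\Box$. The factor $\theta$ makes $X=\tilde\nabla r$ a null vector field, that is, $Xr=0$. For a real function $u$ and a weight $w(r)$, write $q=\mathsf h(\tilde\nabla u,\tilde\nabla u)$. Then
\begin{multline*}
\operatorname{div}_{\mathsf h}\Big(w\big[(Xu)\tilde\nabla u-\tfrac12qX\big]\Big)\\
=w'(Xu)^2+w\big[\tilde\nabla^2r(\tilde\nabla u,\tilde\nabla u)-\tfrac12q\,\Box r+Xu\,\Box u\big].
\end{multline*}
Take $0\le w\le5\delta$ with $w=r$ on $[\delta,4\delta]$, $w(5\delta)=0$ and $\abs{w'}\le C$. The vector field on the left, applied to $r$, gives $w(Xu)^2\ge0$. So the integral of its divergence over $\{\delta<r<5\delta\}$ is nonpositive. We sum this inequality over the real and imaginary parts of the entries of $U$.

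By \eqref{hyp}, $\mathsf h$ differs from $\gamma_1\oplus(-\gamma_1)$ by at most $C_\delta\vr^3$ in $C^1$, in the rescaled coordinates. Also $\Box U=\Delta_{\gamma_1,x}U-\theta^{-1}\Delta_{\gamma_2,y}U$ up to $C_\delta\vr^3\abs{\nabla U}$, so $\Box U$ obeys the bound \eqref{equations} when $a$ is small. In all the other factors we replace $\mathsf h$ by $\gamma_1\oplus(-\gamma_1)$. Since $k\ge\vr^2$, this costs at most $C_\delta a\,\fn+C\abs S^2$. After the replacement,
\[
\tilde\nabla U=(\nabla_xU,-\nabla_yU),\qquad XU=\gamma_1(\nabla_xr,\nabla^hU),\qquad\abs q\le C\abs{\nabla^hU}\abs{\nabla U}.
\]
By \eqref{convexity} the Hessian term is nonnegative, and in the inner region the first two terms together are at least
\[
c\,\fn_0,\qquad\fn_0=\abs{\nabla^hU}^2+\delta^2k\abs{\nabla_x^\perp U}^2 .
\]
By \eqref{sizes}, \eqref{geometry} and \eqref{equations}, the last two terms are bounded by
\[
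C\abs{\nabla^hU}\big(\delta^2\ell^2\abs{\nabla U}+\delta\vr\abs{\nabla U}+\delta\ell^2\abs U+\delta\abs S\big)\le C(\delta+\lambda^{-1/2})\fn+C\abs S^2 .
\]
If $a$ is small in terms of $\delta$, we conclude that
\begin{equation} \label{morawetz}
\int_{\rm in}\fn_0\le C\delta\int_{\rm in}\fn+C\int_{\rm out}\fn+C'\Theta^2 .
\end{equation}

It remains to recover $U$ and its radial derivative. For fixed $r$, let $\phi(y)$ be the $L^2$ norm of $v\mapsto U(\exp_yrv,y)$ on the unit sphere. Since $\Delta_{\gamma_1}\psi\ge c\ell^2$ and $\abs{\nabla\psi}\le C\ell$, integration by parts in $\int\phi^2\Delta_{\gamma_1}\psi$ gives the Hardy inequality $\int\ell^2\phi^2\le C\int\abs{\nabla\phi}^2$. If $y$ moves with unit velocity $\dot y$ and $v$ is parallel, the Jacobi equation shows that $\exp_yrv$ has velocity $P\dot y+O(\delta^2\ell^2)$. Hence
\begin{equation} \label{hardy}
\int_{\rm in}\ell^2\abs U^2\le C\int_{\rm in}\big(\abs{\nabla^hU}^2+\delta^4\ell^4\abs{\nabla_xU}^2\big)\le C\int_{\rm in}(\fn_0+\delta^2\fn).
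\end{equation}
Next fix $y$ and use the polar coordinates $(r/\delta,v)\in(1,4)\times S^2$. The equation in $x$ expresses the second radial derivative of $U$ through second angular derivatives and lower order terms, with coefficients uniformly bounded in $C^1$. So $\delta\p_rU$ and all its first derivatives are bounded in $H^{-1}$ by $C(\delta\norm{\nabla_x^\perp U}+\norm U)$. The inequality $\norm\phi_{L^2}\le C(\norm\phi_{H^{-1}}+\norm{d\phi}_{H^{-1}})$ of Lions and Ne\v cas \cite{Ne} gives the same bound for $\delta\norm{\p_rU}$. Square, multiply by $k(y)\le2\ell^2$ and integrate in $y$. Together with \eqref{hardy} this gives
\[
\int_{\rm in}\fn\le C\int_{\rm in}(\fn_0+\delta^2\fn).
\]
We now fix $\delta$ so small that this and \eqref{morawetz} imply \eqref{inward}.

\medskip
\emph{Step 2: the outer region is small compared with the inner one.} Fix $y\in\Omega_a$ and write $z=x-y$. Norms in this step are taken in $x$, with Lebesgue measure. For a positive integer $\tau$ let $[v]=\sum_{\abs\alpha\le2}\norm{\abs z^{\tau+\abs\alpha}\p^\alpha v}$. If $b\le c/\tau$, then
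\begin{equation} \label{weighted}
[v]\le C\tau\norm{\abs z^{\tau+2}L_1v},\qquad v\in C_c^\infty(B(y,2b)\setminus\{y\}),
\end{equation}
with $C$ independent of $\tau$. To see this for the Euclidean Laplacian, take the Fourier transform of $\abs z^{\tau+3/2}v$ in $\log\abs z$. On spherical harmonics of degree $n$, the operator $\abs z^2\Delta$ becomes multiplication by $(i\xi-\tau-\frac32-n)(i\xi-\tau-\frac12+n)$, whose modulus is at least $c\tau^{-1}(\abs\xi+\tau+n)^2$. The difference between $L_1$ and $\Delta$ contributes at most $C\tau b[v]$, which is absorbed.

Let $v_0=\vartheta R$ and $v_i=(\p_{x_i}+\p_{y_i})v_0$ for $i=1,2,3$. In the variable $x$,
\[
L_1v_0=0,\qquad L_1v_i=-[\p_i,L_1]v_0 .
\]
For a set $Y$ of points $x$ put
\[
\mathcal E(Y)=\sum_{i=1}^3\norm{v_i}_{L^2(Y)}+\lambda\norm{v_0}_{L^2(Y)}+\lambda\vr\norm{\p_xv_0}_{L^2(Y)},
\]
and let $\cA=\{1.1s<\abs z<3s\}$, which lies well inside the inner region. Since $P=I+O(\ell)$ and $\p\log\vr=O(\lambda)$, the length of $\nabla^hU$ is comparable to $\vr^2\sum_{i\geq1}\abs{v_i}$, up to an error $O(\vr^2\lambda)(\abs{v_0}+\vr\abs{\p_xv_0})$. Using \eqref{sizes}, and an interior estimate for $\p_xv_0$ on $\cA$, we get
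\begin{equation} \label{compare}
\norm{\fn^{1/2}}_{L^2(\rm out)}\le C\vr^2\mathcal E({\rm out}),\qquad\vr^2\mathcal E(\cA)\le C\norm{\fn^{1/2}}_{L^2(\rm in)} .
\end{equation}
Let $\chi$ be a cutoff supported in $\frac32s<\abs z<2b$ and equal to $1$ for $2s\le\abs z\le b$. Apply \eqref{weighted} to $\chi v_0$ and to $\chi v_i$. The commutators near $\abs z=2s$ are bounded by interior estimates in $\cA$, and those in $b\le\abs z\le2b$ by \eqref{e2}. With $e=e(f(y))$, we obtain
\begin{align*}
[\chi v_0]&\le C\tau(2s)^\tau\norm{v_0}_{L^2(\cA)}+C'e,\\
[\chi v_i]&\le C\tau(2s)^\tau\big(\norm{v_i}_{L^2(\cA)}+\norm{v_0}_{L^2(\cA)}\big)+C\tau[\chi v_0]+C'e .
\end{align*}
In the outer region $\chi=1$ and $\abs z\ge3s$. As $1\le\lambda\le1/\vr$, it follows that
\[
\mathcal E({\rm out})\le C\tau^2(2/3)^\tau\mathcal E(\cA)+C'\vr^{-\tau-1}e .
\]
Insert \eqref{compare}, square and integrate in $y$. For $N\ge\tau+2$ we find
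\[
\int_{\rm out}\fn\le C\tau^4(2/3)^{2\tau}\int_{\rm in}\fn+C'\Theta^2 .
\]
Fix $\tau$ so large that the first term can be absorbed in \eqref{inward}. Then fix $b$ so that \eqref{initial} and \eqref{weighted} hold, and put $N=\max(N_0,\tau+2)$. We obtain $\int_{\rm in}\ell^2\abs U^2\le C'\Theta^2$. On $\Sigma_{a/2}$ the measure $\ell^2\abs U^2dV$ is comparable to $\ell^2\vr^{-4}\abs R^2dx\,dy\ge\abs R^2dx\,dy$, and the result follows.
\end{proof}

\section{Recovering the coefficients} \label{sec:recovery}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $\delta,b,N$ by Proposition \ref{prop:estimate}, and put $m=2\max(N,6)$. Since $g_2-g_1$ vanishes in $W$, we have $\fm\le Cf^6$ on $\Omega_a$. Fix $a$ so small that the results of Section \ref{sec:estimates} apply, that $a\le\kappa_0$ and $3\delta a\le b/20$ in Proposition \ref{prop:transfer}, and that
\begin{equation} \label{flat}
\fm\le f^3/16\quad\text{on }\Omega_a .
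\end{equation}

Suppose \eqref{hyp} holds for some $\sigma$, and let $Y=\norm R_{L^2(\Sigma_{a/2})}$, which is finite. Then
\[
e(\kappa)\le C'\vr_\kappa^{m/2}(1+Y)^{1/2},\qquad0\le\kappa\le a .
\]
For $\kappa\le a/2$ this is Proposition \ref{prop:transfer}. For larger $\kappa$ it is trivial, because $\vr_\kappa\ge a/4$. Proposition \ref{prop:estimate} now gives $Y\le C'(1+Y)^{1/2}$. Therefore $Y\le C'$, and
\begin{equation} \label{final}
e(\kappa)\le C'\vr_\kappa^6 .
\end{equation}
By \eqref{e1}, $\fm\le C'\vr^6$. Where $f\le2\eta$ we also have $\fm\le C\eta^6$, so $\fm\le C'\eta^3\vr^3$. We fix $\eta$ so that this is at most $\vr^3/2$. Where $f\ge2\eta$, the same bound follows from \eqref{flat} and $\vr\ge f/2$. In view of Lemma \ref{lemma:tube}, we have shown that \eqref{hyp} implies
\begin{equation} \label{improved}
\fm(y)\le\vr(y)^3/2\quad\text{and}\quad Z_y\subset\overline B(y,s(y)/2)\quad\text{for }y\in\Omega_a .
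\end{equation}

The function $\vr$ is positive and continuous on $(0,\eta]\times\Omega_a$. So the set of $\sigma\in(0,\eta]$ for which \eqref{improved} holds is both closed and open. It contains $\sigma=\eta$: in that case $\vr\ge f$ by \eqref{rho_bounds}, and \eqref{initial} and \eqref{flat} apply. Hence \eqref{final} holds for all $\sigma$. Letting $\sigma\to0$ gives $e(\eta/2)=0$. Thus $u_2=Tu_1=u_1$ in $\Omega_{\eta/2}$, and $W\cup\Omega_{\eta/2}$ is a neighborhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize both media by \eqref{normalization}, extend them by Proposition \ref{prop:cap}, and fix a ball $O_0\Subset O$. Let $x$ be an interior point of $\tilde M_1$, let $y\in\tilde M_2$, and let $\mathcal I:T_x\tilde M_1\to T_y\tilde M_2$ be a linear isomorphism. We call $(x,y,\mathcal I)$ a \emph{match} if
\[
G_1\jmath(x)=\mathcal I^*G_2\jmath(y)\quad\text{for all }\jmath\in C_c^\infty(O_0).
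\]
By Lemma \ref{lemma:jets}(c) and the boundary condition, $y$ must be interior. By the same lemma, each of $x$ and $y$ determines the whole triple.

Let $\cU$ be the open set of interior points near which there is a local isomorphism $F$ of the media such that all $(x,F(x),dF_x)$ are matches. These maps fit together to an injective map $F$ on $\cU$. We have $O\subset\cU$ and $F|_O=\mathrm{Id}$. Let $\cU_0$ be the component containing $O_0$. Unique continuation from $O_0$ in the second variable gives $G_1=(F\times F)^*G_2$ on $\cU_0\times\cU_0$, off the diagonal.

Suppose that $\cU_0$ is not the whole interior. Then some small convex ball $B\subset\cU_0$ has on its boundary an interior point $x_0\notin\cU$. As $F$ is a local isometry, $F|_B$ has a limit $y_0$ at $x_0$, and $dF$ converges along a sequence to an isometry $\mathcal I$. So $(x_0,y_0,\mathcal I)$ is a match. In particular $y_0$ is interior, and neither point lies in $O$.

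Choose six sources such that the fields $G_1\jmath$ form a frame near $x_0$. The fields $G_2\jmath$ then form a frame near $y_0$. In these frames constants are solutions, and $G_1\jmath=(G_2\jmath)\circ F$ on $B$ near $x_0$ for every source. Next, if $v\in\mC^3\setminus0$, the vectors $hv$ with $h$ symmetric and trace free fill $\mC^3$. By Lemma \ref{lemma:jets}, the first component of a field $G_1\jmath$ vanishing at $x_0$ can therefore have any differential there. Choose three sources for which the real parts of these components are coordinates near $x_0$. The corresponding functions on $\tilde M_2$ are coordinates near $y_0$, since the differentials are related by $\mathcal I$. In these charts $F|_B$ is the identity. After a common change of coordinates which flattens $\p B$, conditions (A1) and (A2) hold.

By Theorem \ref{thm:local}, all pairs $u_j=G_j\jmath$ have equal components in a fixed ball around $0$. Viewed as pairs of $1$-forms, they satisfy $u_1=Su_2$ for a smooth $6\times6$ matrix $S$, equal to $I$ in $W$. If $u_2(x)=0$, then $u_1(x)=0$ and hence $du_1(x)=0$. By Lemma \ref{lemma:jets}, this means that for each $3\times3$ block $S'$ of $S$, the matrix $S'h$ is symmetric for every symmetric $g_2$-trace free $h$. In an orthonormal basis, diagonal matrices $h$ show that $S'$ is diagonal, and the others show that it is scalar. So $S$ is a $2\times2$ matrix of functions.

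Write the equations as $du_j=\mathcal J_j*_ju_j$, where $\mathcal J_j=i\omega\left(\begin{smallmatrix}0&\mu_j\\-\eps_j&0\end{smallmatrix}\right)$. Since $u_2(x)$ is arbitrary, for all covectors $\alpha,\beta$ we get
\[
\mathcal J_1S\ \alpha\wedge*_1\beta-S\mathcal J_2\ \alpha\wedge*_2\beta=\alpha\wedge dS\wedge\beta .
\]
The left side is symmetric in $\alpha,\beta$ and the right side is antisymmetric. Hence $dS=0$, so $S=I$, and $\eps_1*_1=\eps_2*_2$, $\mu_1*_1=\mu_2*_2$ on $1$-forms. By \eqref{normalization} this gives $*_1=*_2$, which in dimension three means $g_1=g_2$. The two media agree near $0$, and so $x_0\in\cU$, a contradiction.

Thus $F$ is defined on the whole interior. Exchanging the media produces its inverse. An isometry of the interiors extends to their metric completions, and it is smooth up to the boundary, as one sees in boundary normal coordinates. Since $F|_O=\mathrm{Id}$, it maps $M_1$ onto $M_2$ and fixes $\Gamma_0$. An isometry is determined by its restriction to an open piece of the boundary, so $F|_{M_1}$ does not change when $\Gamma_0$ is enlarged. Hence $F|_\Gamma=\mathrm{Id}$. Undoing the normalization gives the function $c$.
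\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Theorem \ref{thm:main} gives $F$ with $F^*g=c^2g$ and $F|_\Gamma=\mathrm{Id}$. On $\Gamma$ we then have $c=1$ and $dF=I$. The surface $\Gamma$ has the same mean curvature for $g$ and $c^2g$, so also $dc=0$ on $\Gamma$. The transformation laws for the connection and the Ricci tensor express the second derivatives of $F$ and $c$ through $(F,dF,c,dc)$. Along any curve this is an ODE system, which is also solved by $F=\mathrm{Id}$, $c=1$. Hence $F=\mathrm{Id}$ and $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Write $\mu_j=\alpha_j\eps_j$ and put $g_j=\det(\eps_j)\eps_j^{-1}$, so that $(\det g_j)^{1/2}g_j^{-1}=\eps_j$. Then \eqref{maxwell_omega} is the system \eqref{maxwell} for the medium $(\overline\Omega,g_j,1,\alpha_j)$. Theorem \ref{thm:main} gives $c=1$, $F^*g_2=g_1$ and $F^*\alpha_2=\alpha_1$, which is the claim.
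\end{proof}

\section{Nonuniqueness without scalar impedance} \label{sec:counter}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Choose a ball $B\Subset\Omega$ so small that vacuum is nonresonant in it. We may assume $B=\{r<r_0\}$, where now $r=\abs x$. Let $\phi(r)$ be real, with $\phi-1\in C_c^\infty(0,r_0)$ small and not identically zero. Put
\[
\beta e^{i\omega s}=(\phi+i\phi'/\omega)e^{i\omega r},\qquad\beta>0,\qquad s=r+\frac1\omega\arctan\frac{\phi'}{\omega\phi},
\]
and define
\begin{equation} \label{example}
\mu=\phi^{-2},\qquad\eps_{\rm t}=\phi^2+\frac{\phi\phi''}{\omega^2},\qquad\eps_{\rm r}=\eps_{\rm t}\Big(\frac s{rs'}\Big)^2 .
\end{equation}
The permeability is the scalar $\mu$. The permittivity $\eps$ has eigenvalue $\eps_{\rm r}$ in the radial direction and $\eps_{\rm t}$ in the tangential directions. One computes $s'=\eps_{\rm t}/\beta^2>0$, and $s=r$ near $0$ and $r_0$. So the coefficients are smooth, they equal $I$ outside a shell in $B$, and they tend to $I$ in $C^\infty$ as $\phi\to1$. If $\eps$ were scalar, then $s=rs'$, so $s=r$ and $\phi'=0$. This is excluded.

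Expand a solution in $B$ in vector spherical harmonics. The terms of degree $0$ are closed forms, and so they vanish by the equations. Let $Y$ be a spherical harmonic of degree $n\ge1$, let $\nu=n(n+1)$, and let $\star$ be the Hodge star of $S^2$. To $Y$ correspond two uncoupled modes, determined by $E=u(r)\star dY$ and by $H=v(r)\star dY$. For them the Maxwell equations reduce to
\begin{equation} \label{modes}
\Big(\frac{u'}\mu\Big)'+\omega^2\eps_{\rm t}u=\frac{\nu u}{r^2\mu},\qquad\Big(\frac{v'}{\eps_{\rm t}}\Big)'+\omega^2\mu v=\frac{\nu v}{r^2\eps_{\rm r}} .
\end{equation}
In vacuum both equations read $V''+\omega^2V=\nu V/r^2$. We claim that the substitutions
\[
u(r)=V(r)/\phi(r),\qquad v(r)=\beta(r)V(s(r))
\]
turn the two equations \eqref{modes} into the vacuum equation, for all $\nu$ at once. For the first this follows from $(\phi^2u')'=\phi V''-\phi''V$. For the second, $w=\beta e^{i\omega s}$ satisfies $w'/\eps_{\rm t}=i\omega e^{i\omega r}/\phi$, and hence $(w'/\eps_{\rm t})'+\omega^2\mu w=0$. Together with $\beta^2s'=\eps_{\rm t}$ this gives
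\[
\Big(\frac{v'}{\eps_{\rm t}}\Big)'+\omega^2\mu v=\frac{\beta s'^2}{\eps_{\rm t}}(V''+\omega^2V)(s),
\]
and the claim follows from the definition of $\eps_{\rm r}$.

Both substitutions are invertible and are the identity near $r=0$ and $r=r_0$. So each mode in $B$ corresponds to a smooth vacuum mode with the same $tE$ and $tH$ on $\p B$. Now take a solution in $\Omega$ for the medium \eqref{example}, and replace it in $B$ by the vacuum solution with the same $tE$ on $\p B$. Comparing modes, we see that $tH$ on $\p B$ is unchanged too. The result is thus a vacuum solution in $\Omega$ which agrees with the original one outside $B$. If $tE=0$ on $\p\Omega$, it vanishes, and then so do all the original modes. Hence the medium is nonresonant, and its admittance map is that of vacuum.
\end{proof}

\appendix

\section{Jets of solutions} \label{app:jets}

\begin{proof}[Proof of Lemma \ref{lemma:jets}]
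The lowest order Taylor term of a solution at $x$ is closed and coclosed for the metric $g(x)$. So the kernel of $J_x^l\to J_x^{l-1}$ is contained in $\cG_l$.

For the converse, dilate a coordinate ball of radius $s$ around $x$ to unit size. The frequency becomes $s\omega$, and the coefficients tend to constants as $s\to0$. Let $\phi,\psi$ be harmonic polynomials, and solve $d(\eps*d\phi_s)=d(\mu*d\psi_s)=0$ with their boundary values. For a closed $2$-form $\beta\in L^2$, take a primitive depending linearly and boundedly on $\beta$, and correct it by the gradient of an $H^1_0$ function. This gives uniformly bounded operators $S_\eps,S_\mu$ as in Lemma \ref{lemma:boundary}. For small $s$, a Neumann series solves
\[
E=d\phi_s+is\omega S_\eps(\mu*H),\qquad H=d\psi_s-is\omega S_\mu(\eps*E).
\]
These are solutions. They tend to $(d\phi,d\psi)$ in $L^2$, and hence locally in $C^\infty$. Therefore $\dim J^l_x\ge\sum_{k\le l}\dim\cG_k$. So equality holds, and the kernel is $\cG_l$.

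Let $B$ be a union of one or two disjoint small closed balls which does not contain $O_0$. Suppose that $\jmath_0\in L^2$ is supported in $B$ and that $\br{G\jmath,\jmath_0}=0$ for all $\jmath\in C_c^\infty(O_0\setminus B)$. By symmetry $G\jmath_0$ vanishes in $O_0\setminus B$, and by unique continuation it vanishes outside $B$. If $u$ is a solution near $B$, then $\br{u,\jmath_0}=\br{u,\cM G\jmath_0}=0$. So the fields $G\jmath$ approximate $u$ in $L^2(B)$, and their jets at the centers converge. As jet spaces are finite dimensional, (b) and (c) follow. Finally $J^l$ has constant rank and is locally spanned by smooth sections, which gives (a).
\end{proof}

\section{Extension of bisolutions} \label{app:cross}

We include the proof for completeness. It follows the same lines as \cite[Section 3]{CJLT} and \cite{OA1}. The use of doubly orthogonal bases for separately harmonic functions goes back to \cite{Ze}.

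\begin{proof}[Proof of Lemma \ref{lemma:cross}]
In each factor choose coordinates centered at the given point, with $h_j=x_1$. For small $c>0$ the function $\varphi=x_1-cx_1^2-c\abs x^2$ is still a Carleman weight. Take $\rho$ small and then $0<s\ll c\rho^2$, and consider the convex sets
\begin{gather*}
A=\{\abs x<\rho,\ x_1>s\},\qquad A'=\{\abs x<2\rho,\ x_1>-s+s^3\},\\
V=\{\abs x<\rho/2,\ \varphi>-s^3\}.
\end{gather*}
The bisolution $K$ is bounded on $A\times A'$ and on $A'\times A$.

Let $u$ be a solution in $A'$. Apply \eqref{carleman} with the weight $\varphi$ to $\chi u$, where $\chi$ is supported in $\{\abs x<\rho,\ -s+s^3<x_1<s+2s^3\}$ and equals $1$ on $\{\abs x\le\rho/2,\ -s+2s^3\le x_1\le s+s^3\}$. The top part of the support of $d\chi$ lies in $A$, and there $\varphi\le s-cs^2+O(s^3)$. On the rest of this support, $\varphi\le-s-cs^2+O(s^3)$. Interior estimates give
\[
\norm u_{L^2(V)}\le C\big(e^{\tau\alpha}\norm u_{L^2(A)}+e^{-\tau\beta}\norm u_{L^2(A')}\big),\qquad0<\alpha<\beta .
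\]
Optimizing in $\tau$, we get, in both factors,
\begin{equation} \label{three}
\norm u_{L^2(V)}\le C\norm u_{L^2(A)}^\theta\norm u_{L^2(A')}^{1-\theta}\quad\text{for some }\theta>1/2 .
\end{equation}

On the Hilbert space of $L^2$ solutions of $\cM_1$ in $A'$, restriction to $A$ is injective and smoothing. So there is an orthonormal basis $(u_n)$ which is also orthogonal in $L^2(A)$, and $s_n=\norm{u_n}_{L^2(A)}>0$ decays faster than any power of $n$. For $y\in A$ expand $K(x,y)=\sum u_n(x)\otimes v_n(y)$, so that $\norm{v_n}_{L^2(A)}\le C$. The formula
\[
v_n(y)=s_n^{-2}\int_A\overline{u_n(x)}\cdot K(x,y)\,dx
\]
extends $v_n$ to a solution of $\cM_2$ in $A'$ with norm at most $C/s_n$. By \eqref{three}, the $n$th term of the series has norm at most $Cs_n^{2\theta-1}$ in $L^2(V\times V)$. The series therefore converges to a bisolution in $V\times V$. It equals $K$ for $y\in V\cap A$, and hence on the connected set $(V\times V)\cap\{x_1+y_1>0\}$.
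\end{proof}

\end{document}
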